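\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}{\noindent{\it Proof}.}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}
\title[Contractively complemented subspaces]{Classification of contractively complemented subspaces of noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any von Neumann algebra and let $1\le p<\infty$, $p\ne2$. We show that a closed subspace of $L^p(M)$ is contractively complemented if and only if its image under the Mazur map is the range of a contractive projection on the predual of $M$. Each such subspace is therefore supported by a $JW^*$-subtriple of $M$, and this triple is a complete isometric invariant. This solves a problem of Arazy and Friedman. It also shows that for $p>1$ every $2$-contractive projection is completely contractive.

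We apply this to the Hilbertian subspaces. In any infinite dimension they are parametrized by the probability measures on $[0,1]$. The measure is a complete operator space invariant unless $p$ is an even integer, in which case exactly its moments of order less than $p/2$ matter. The four spaces $R$, $C$, $R\cap C$ and $\Phi$ in the classification of Neal and Russo are the supports of these subspaces.
\end{abstract}

\maketitle

\section{Preliminaries}

This paper has two aims. The first is to describe every contractively complemented subspace of $L^p(M)$, for an arbitrary von Neumann algebra $M$ and $1\le p<\infty$, $p\ne 2$ (Theorem~\ref{thm:1} in section 3). The second is to classify the Hilbertian ones up to complete isometry (Theorems~\ref{thm:2} and~\ref{thm:3} in section 4). Section 2 contains the local analysis on which both rest.

Our starting point is \cite[Theorem 2]{NR}, published as part of \cite{NRR}. It states that a separable infinite dimensional Hilbertian range of a contractive projection on a $C^*$-algebra has a support completely isometric to $R$, $C$, $R\cap C$ or $\Phi$. By duality this is a theorem about subspaces of $L^1$. We extend it to every exponent and every dimension, refine the four cases to a complete invariant, and obtain a structure theorem with no Hilbertian hypothesis. Hilbertian $JC^*$-triples of arbitrary dimension were classified as operator spaces by Bunce and Timoney \cite{BT}.

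Contractively complemented subspaces of $L^p(M)$ were known for commutative $M$ \cite{Ando}, for the Schatten classes \cite{AF78,AF92}, and for $p=1$ \cite{FR85}. The general problem was posed in \cite[p.~99]{AF92} and is recorded as open in \cite{Arh26}. It has been solved for projections which are $2$-positive \cite{AR} and, for $\sigma$-finite $M$, positive \cite{Arh19} or contractively decomposable \cite{Bof}. That $2$-contractive projections are completely contractive was proved for the Schatten classes in \cite{LRR}. In \cite{Arh26} it is proved for $p=4,6$ and their conjugates, and for finite rank projections on tracial spaces. Corollary~\ref{cor:cc} removes these restrictions.

Several ideas are borrowed. Differentiating the duality map is the method of \cite{AF92}, and the resulting Hilbert space geometry is studied in \cite{Arh26}. The role of even functions of the modular operator was found, for positive projections on von Neumann algebras, by Haagerup and St{\o}rmer \cite{HS}. Changing the exponent in order to reach polar parts goes back to \cite{Ando}.

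\subsection{Noncommutative $L^p$-spaces}
We use Haagerup's construction; see \cite{Terp} and, for complex degrees, \cite{Yam}. Let $\cR$ be the crossed product of $M$ by a modular group, with dual action $\theta$ and canonical trace $\tau$. The $\tau$-measurable operators form a complete metrizable topological $*$-algebra $L^0$ under convergence in measure. For $\re z\ge0$, the elements of \emph{degree} $z$ form the closed subspace
\[
L_z=\{a\in L^0:\theta_s(a)=\ee^{-sz}a\text{ for all real }s\}.
\]
Thus $L_0=M$, $L_{1/p}=L^p(M)$, $L_zL_w\subset L_{z+w}$ and $L_z^*=L_{\bar z}$. For $0<\re z\le1$ the norm $\|a\|=(\tr|a|^{1/\re z})^{\re z}$ induces the measure topology on $L_z$. H\"older's inequality holds, and $\tr(ab)=\tr(ba)$ when the degrees add up to $1$. Adjoints of maps refer to the duality $\ip ab=\tr(ab^*)$ between $L_z$ and $L_{1-\bar z}$. Matrix norms on $L^p(M)$ are those of $L^p(M_n\otimes M)$.

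We write $a=u_a|a|$ for the polar decomposition. Powers of a positive operator are taken on its support. For $a\in L_\beta$ with $\beta>0$, put
\[
a^{[z]}=u_a|a|^{z/\beta}\in L_z .
\]
For real $z>0$ this is the \emph{Mazur map}. The following standard facts will be used throughout.

\begin{description}
\item[(F1)] If $f$ is continuous on $[0,\infty)$ and $f(0)=0$, then $a\mapsto u_af(|a|)$ is continuous on $L^0$ \cite{Tik}. The continuity is joint in $a$ and $f$ for locally uniform convergence of $f$. In particular the Mazur maps are homeomorphisms.
\item[(F2)] If $c_i\to c$ boundedly and strong$^*$ in $\cR$, and $a\in L_z$ with $\re z>0$, then $c_ia\to ca$ and $ac_i\to ac$ in measure. By the Krein--\v Smulian theorem, $\{c\in\cR:ca+ac\in\mathcal Y\}$ is then weak$^*$-closed for every closed subspace $\mathcal Y$ of $L^0$.
\item[(F3)] Let $h_i\in L_1$ be positive and let each $b_i$ have some degree. The product $b_0h_1^{z_1}b_1\cdots h_n^{z_n}b_n$ is continuous in measure for $\re z_i\ge0$, as long as its degree has positive real part. Suppose the $z_i$ depend affinely on complex parameters and the degree is a constant in $(0,1]$. Then the product is bounded in norm, and analytic where all $\re z_i>0$. So an identity between such products, or their traces, persists if it holds on an open set of real parameters, or on one edge of a strip. We call this \emph{analytic continuation}.
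\item[(F4)] For $m\in M$, $0\le h\in L_1$ and $t>0$, we have $\tau(m1_{(t,\infty)}(h))=\tr(mh)/t$. (For $m\ge0$, evaluate the dual weight with density $h^{1/2}mh^{1/2}$ at $h^{-1}1_{(t,\infty)}(h)$.)
\end{description}

\subsection{Subtriples and contractive projections}
A \emph{subtriple} of $L^0$ is a linear subspace closed under $a\mapsto aa^*a$, or equivalently under
\[
\{a,b,c\}=\tfrac12(ab^*c+cb^*a).
\]
By approximation with odd polynomials, a closed subtriple is stable under the operations in (F1), hence under the Mazur maps. A \emph{$JW^*$-subtriple} of $M$ is a weak$^*$-closed subtriple.

For $x$ with $u_x=u\in M$, put $l=uu^*$ and $r=u^*u$. The Peirce projections are
\[
P_2(x)a=lar,\quad P_1(x)a=la(1-r)+(1-l)ar,\quad P_0(x)a=(1-l)a(1-r),
\]
and we put $Q(x)a=ua^*u$. These maps are contractive on each $L^p(M)$. The map
\[
G_t(x)=\ee^{2it}P_2(x)+\ee^{it}P_1(x)+P_0(x)
\]
is multiplication by the unitaries $\exp(itl)$ on the left and $\exp(itr)$ on the right. The \emph{support} of a subspace $X\subset L^p(M)$ is the weak$^*$-closed span of $\{u_x:x\in X\}$.

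\begin{lemma}\label{lem:known}
Let $X$ be a closed subspace of $L^p(M)$.
\begin{description}
\item[(a)] If $1<p<\infty$, then $X$ is contractively complemented if and only if $X^{[1-1/p]}$ is linear. The projection is then unique, and its adjoint has range $X^{[1-1/p]}$.
\item[(b)] Let $p=1$. Suppose $Z\subset M$ is a weak$^*$-closed subspace which contains all $u_x$, $x\in X$, and that no non-zero element of $Z$ annihilates $X$. Then $X$ is contractively complemented.
\item[(c)] If $p=1$ and $X$ is contractively complemented, then its support $Z$ is a $JW^*$-subtriple. There is a normal contractive projection $P$ of $M$ onto $Z$ whose preadjoint has range $X$, and
\begin{equation}\label{eq:CE}
P\{a,b,c\}=\{a,b,Pc\},\quad P\{a,c,b\}=\{a,Pc,b\}\qquad(a,b\in Z,\ c\in M).
\end{equation}
\end{description}
\end{lemma}
\pf\ Part (a) is due to Calvert \cite{Cal} and Cohen and Sullivan \cite{CS}. In (b), restriction maps $X$ isometrically onto a dense subspace of $Z_*$, hence onto $Z_*$. The composition $L^1(M)\to Z_*\cong X$ is the required projection. For (c) see \cite[Theorem 2]{FR85} and \cite[Lemma 3.2]{EHR}, as set out in \cite[Example 2]{NR}. Formula \eqref{eq:CE} is \cite[Corollary 1]{FR84}.\qed

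\section{Peirce spaces of a contractively complemented subspace}

In this section and in subsection 3.1, $M$ is $\sigma$-finite, $0\le\alpha<1/2$, and $P\ne0$ is a contractive projection on $L_\alpha$. If $\alpha=0$, we assume that $P$ is as in Lemma~\ref{lem:known}(c), and $P^*$ denotes its preadjoint. Put
\[
\Sigma=(\ran P^*)^{[1]},\qquad X^\beta=\Sigma^{[\beta]}\quad(\beta>0).
\]
Then $X^{1-\alpha}=\ran P^*$, and $X^\alpha=\ran P$ if $\alpha>0$. The other sets $X^\beta$ are closed, but they are not yet known to be linear.

For non-zero $x\in\Sigma$ put
\[
V_j^z(x)=P_j(x)L_z,\qquad X_j^\beta(x)=X^\beta\cap V_j^\beta(x).
\]
The Mazur maps preserve Peirce spaces, so $X_j^\beta(x)=X_j^1(x)^{[\beta]}$. Define
\[
\Lambda_wa=|x^*|^wa+a|x|^w,\qquad
\iota_wa=\begin{cases}|x^*|^{w/2}a|x|^{w/2},&a\in V_2^z(x),\\ \Lambda_wa,&a\in V_1^z(x).\end{cases}
\]
We write $\Lambda^x_w$ and $\iota^x_w$ when the point matters. The maps $\iota_w:V_j^z\to V_j^{z+w}$ are injective, form a semigroup, and satisfy $\iota_w^*=\iota_{\bar w}$. They have dense range if $\re(z+w)>0$, and they are surjective isometries if $\re w=0$. Let $T$ be the self-adjoint operator on $V_2^{1/2}(x)$ given by $\ee^{isT}\xi=|x^*|^{is}\xi|x|^{-is}$.

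Regarding $M$ as a corner of $M_2(M)$, we may assume that every $u_x$, $x\in\Sigma$, extends to a unitary. Multiplication by a unitary respects all the notions above. So in proving a statement about a point $x$, we may suppose that $x=h\ge0$. We then denote the support of $h$ by $e$.

In that case let $\cA$ be the set of elements of $eMe$ with compact spectrum for the group $a\mapsto h^{is}ah^{-is}$. Smooth functions of $T$ act on $\cA$, compatibly with $\iota_{1/2}$, and
\begin{equation}\label{eq:mod}
h^zah^w=\iota_{z+w}\bigl(\ee^{(z-w)T/2}a\bigr)\qquad(a\in\cA).
\end{equation}
Every $a\in eMe$ is a bounded strong$^*$ limit of elements $f_n(T)a\in\cA$, with $f_n\in C_c^\infty(\mathbb R)$ real and even.

\subsection{The Hilbert space at a point}

\begin{lemma}\label{lem:local}
Let $0\ne x\in\Sigma$ and $\gamma=\frac12-\alpha$. Then $P$ commutes with $Q(x)$ and with each $P_j(x)$. For $j=1,2$ there is an orthogonal projection $E$ on $V_j^{1/2}(x)$ with $E\iota_\gamma=\iota_\gamma P$ on $V_j^\alpha(x)$. For $j=2$, it commutes with the even functions of $T$.
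\end{lemma}
\pf\ Let $x=h\ge0$. Suppose first that $\alpha=1/p>0$, and put $J(a)=a^{[1-\alpha]}$ for $a\in L_\alpha$. Since $p>2$, the map $J$ is Lipschitz on bounded sets, by Ricard's theorem \cite{Ric}. We compute its derivative at $h^\alpha$.

Consider the directions
\begin{equation}\label{eq:dir}
y=iah^\alpha+ih^\alpha b+ch^\alpha+y_0 .
\end{equation}
Here $a,b\in M$ are self-adjoint, $c\in eMe$ is self-adjoint and commutes with $h$, and $y_0\in V_0^\alpha$. These directions form a dense real subspace of $L_\alpha$. Indeed, suppose $\re\ip yw=0$ for all of them. Then $P_0(x)w=0$, $h^\alpha w^*=wh^\alpha$ and $w^*h^\alpha=h^\alpha w$. So $m=wh^\alpha$ is self-adjoint, and
\[
mh^{2\alpha}=h^\alpha w^*h^{2\alpha}=h^{2\alpha}m .
\]
Taking $c=\operatorname{sgn}m$ gives $\tr|m|=0$, so $we=0$. Also $h^\alpha w(1-e)=w^*h^\alpha(1-e)=0$, and hence $w=0$. The directions remain dense if we require $eae,ebe\in\cA$.

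The curve $\ee^{ita}((1+tc)h^\alpha+ty_0)\ee^{itb}$ equals $h^\alpha+ty+o(t)$. Its image under $J$ is
\[
\ee^{ita}\bigl((1+tc)^{p-1}h^{1-\alpha}+J(ty_0)\bigr)\ee^{itb},
\]
and $J(ty_0)=o(t)$. Therefore, for $y$ as in \eqref{eq:dir},
\begin{equation}\label{eq:der}
\frac{d}{dt}J(h^\alpha+ty)\Big|_{t=0}=iah^{1-\alpha}+ih^{1-\alpha}b+(p-1)ch^{1-\alpha}.
\end{equation}

Put $K=V_2^{1/2}\oplus V_1^{1/2}$ and $\Lambda=\Lambda_\gamma$. By \eqref{eq:mod}, $\Lambda:L_\alpha\to K$ has dense range and kernel $V_0^\alpha$. Its adjoint is the injective map $\Lambda:K\to L_{1-\alpha}$. The functions
\[
m_+(t)=\frac{\sinh((1-\alpha)t/2)}{4\sinh(\alpha t/2)\cosh^2(\gamma t/2)},\qquad
m_-(t)=\frac{\cosh((1-\alpha)t/2)}{4\cosh(\alpha t/2)\cosh^2(\gamma t/2)}
\]
are smooth, even and positive, and they tend to $1$ at infinity. Define on $K$
\[
A=\tfrac12(m_++m_-)(T)\oplus1,\qquad B=\tfrac12(m_+-m_-)(T)\,Q(x)\oplus0 .
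\]
Then $A$ is positive and invertible, $B$ is conjugate linear, and $S=\Lambda(A+B)\Lambda$ is symmetric for $\re\ip\cdot\cdot$.

We claim that \eqref{eq:der} equals $Sy$. On $V_0^\alpha$ both vanish, and on $V_1^\alpha$ both equal $\Lambda_{2\gamma}y$. For self-adjoint $a\in\cA$, formula \eqref{eq:mod} gives
\begin{align*}
i(ah^\beta-h^\beta a)&=\iota_\beta(-2i\sinh(\beta T/2)a),\\
i(ah^\beta+h^\beta a)&=\iota_\beta(2i\cosh(\beta T/2)a).
\end{align*}
The first element is self-adjoint and the second is skew-adjoint. On such elements $A+B$ acts as $m_+(T)$ and $m_-(T)$ respectively, while each factor $\Lambda$ contributes $2\cosh(\gamma T/2)$. Together with $4m_+(0)=p-1$, this proves the claim on a dense set of directions. By the Lipschitz property, the derivative exists and equals $Sy$ for every $y\in L_\alpha$.

Since $J(h^\alpha+tPy)\in\ran P^*$, we have $SP=P^*SP$. By symmetry $SP=P^*S$. The linear and conjugate linear parts of $S$ satisfy this relation separately. In particular $\|A^{1/2}\Lambda Py\|\le\|A^{1/2}\Lambda y\|$. So $E\Lambda=\Lambda P$ defines a bounded idempotent $E$ on $K$, with
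\[
AE=E^*A,\qquad BE=E^*B .
\]
Hence $E$ commutes with $A^{-1}B=g(T)Q(x)\oplus0$ and with its square $g(T)^2\oplus0$, where
\[
g(t)=\frac{m_+(t)-m_-(t)}{m_+(t)+m_-(t)}=\frac{\sinh(\gamma t)}{\sinh(t/2)} .
\]
This function is positive and strictly decreasing in $|t|$. Thus $E$ commutes with $P_2(x)$, with every even function of $T$, and with $Q(x)$. It therefore commutes with $A$, which gives $E=E^*$.

It follows that $P_j(x)P=P_j(x)PP_j(x)$ for $j=1,2$. If $y\in\ran P$ and $w=P_j(x)y$, then $P_j(x)Pw=w$, so
\[
\|Pw\|\le\|w\|\le\|(w+Pw)/2\| .
\]
Strict convexity gives $Pw=w$. Hence $\ran P$ is invariant under all the Peirce projections, and so under the isometries $G_t(x)$. By uniqueness $P$ commutes with $G_t(x)$, and thus with each $P_j(x)$. As $\Lambda$ is injective on $V_2^\alpha$, $P$ commutes with $Q(x)$. Finally $\iota_\gamma=(2\cosh(\gamma T/2))^{-1}\Lambda$ on $V_2^\alpha$, so $E\iota_\gamma=\iota_\gamma P$.

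Now suppose $\alpha=0$. Then $e\in\ran P$. By \eqref{eq:CE}, $P$ commutes with $Q(x)$ and with $\{e,e,\cdot\}$, hence with the Peirce projections. The functional $\varphi=\ip\cdot h$ is $P$-invariant, so \eqref{eq:CE} gives
\[
\varphi\{Pa,b,e\}=\varphi\{Pa,Pb,e\}=\varphi\{a,Pb,e\}.
\]
That is, $P$ is symmetric for the form $2\varphi\{a,b,e\}=\ip{\Lambda_1a}b$. On $V_1^0$ this form is $\ip{\iota_{1/2}a}{\iota_{1/2}b}$, which settles $j=1$.

On $eMe$ the map $P$ is a unital contraction, hence positive, and it preserves $\varphi$. Such a map induces, through $\iota_{1/2}$, a contraction $E$ of $V_2^{1/2}$ \cite[Theorem 5.1]{HJX}. Being idempotent, $E$ is an orthogonal projection. On $eMe$ our form is $q(\iota_{1/2}a,\iota_{1/2}b)$, where $q$ is the closed form of $2\cosh(T/2)$, and $\iota_{1/2}(eMe)$ is a core for $q$. So $E$ preserves the domain of $q$ and is symmetric both for $q$ and for the inner product. Hence it commutes with $\cosh(T/2)$.\qed

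\subsection{Changing the exponent}
We use Kosaki's theorem \cite{Kos} in the following form. Let $j\in\{1,2\}$ and $0\le\beta_0<\beta_1\le1$, and embed each $V_j^\beta$, $\beta_0\le\beta\le\beta_1$, in $V_j^{\beta_1}$ by $\iota_{\beta_1-\beta}$. Then these spaces form, isometrically, the complex interpolation scale of the couple $(V_j^{\beta_0},V_j^{\beta_1})$. For $j=2$ this is Kosaki's symmetric embedding for $eMe$. For $j=1$, $V_1^\beta$ is the $\ell^{1/\beta}$-sum of two corners, on which $\iota$ is his left or right embedding for a faithful density $h+h'$ with $hh'=0$.

\begin{lemma}\label{lem:interp}
Fix $0\ne x\in\Sigma$ and $j\in\{1,2\}$, and write $V^z=V_j^z(x)$. Let $0\le\kappa<1/2$. Let $E_\kappa$ be a contractive projection on $V^\kappa$, normal if $\kappa=0$, whose (pre)adjoint $E_{1-\kappa}$ satisfies $E_{1-\kappa}\iota_{1-2\kappa}=\iota_{1-2\kappa}E_\kappa$. Put $\Sigma'=(\ran E_{1-\kappa})^{[1]}$.

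Then there are contractive projections $E_\beta$ on $V^\beta$, for $\kappa\le\beta\le1-\kappa$, with $E_{\beta+w}\iota_w=\iota_wE_\beta$ and $E_\beta^*=E_{1-\beta}$. Moreover:
\begin{description}
\item[(a)] $\ran E_\beta=(\Sigma')^{[\beta]}$ for $\kappa<\beta\le1-\kappa$;
\item[(b)] $\iota_{1/2}u_y\in\ran E_{1/2}$ for every $y\in\Sigma'$.
\end{description}
\end{lemma}
\pf\ Interpolation gives the $E_\beta$, and the two relations hold on the dense ranges of the maps $\iota_w$.

Let $\kappa<\beta_0<\beta<\beta_1<1-\kappa$, and let $\eta\in\ran E_\beta$ have norm one. On the strip $0\le\re z\le1-\kappa$ consider the $V^{1-\kappa}$-valued analytic functions
\[
F(z)=\iota_{1-\kappa-z}\,\eta^{[z]},\qquad G(z)=E_{1-\kappa}F(z).
\]
Identify each $V^{\beta'}$ with its image in $V^{1-\kappa}$. On the line $\re z=\beta_i$, the function $F$ is continuous into $V^{\beta_i}$ and has norm $1$ there, while $G$ has norm at most $1$. Also $F(\beta)=G(\beta)$ has norm $1$ in $V^\beta$.

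By Calder\'on's inequality \cite[Lemma 4.3.2]{BL}, the norm of $(F+G)/2$ at $\beta$ is at most the average of its norms on the two lines against harmonic measure. So $(F+G)/2$ has norm $1$ on those lines. By strict convexity $F=G$ there, and hence on the whole strip.

Taking $z$ real, we get $\iota_{1/2}u_\eta\in\ran E_{1/2}$ and $\eta^{[\beta']}\in\ran E_{\beta'}$ for $\kappa<\beta'\le1-\kappa$. So the closed set $\Sigma''=(\ran E_\beta)^{[1]}$ does not depend on $\beta\in(\kappa,1-\kappa)$. It is contained in $\Sigma'$, and its elements satisfy (b).

If $a\in\ran E_\kappa$, then $(\iota_wa)^{[1]}\in\Sigma''$ for $0<w<1-2\kappa$. Letting $w\uparrow1-2\kappa$ and using (F1), we get $(\iota_{1-2\kappa}a)^{[1]}\in\Sigma''$. The elements $\iota_{1-2\kappa}a$ are dense in $\ran E_{1-\kappa}$, so $\Sigma''=\Sigma'$.\qed

\medskip

Taking adjoints in Lemma~\ref{lem:local} gives $P^*\iota_\gamma=\iota_\gamma E$. So Lemma~\ref{lem:interp} applies with $\kappa=\alpha$, $E_\alpha=P|V_j^\alpha$, $E_{1/2}=E$ and $\Sigma'=X_j^1(x)$.

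\begin{corollary}\label{cor:peirce}
Let $0\ne x\in\Sigma$, $j\in\{1,2\}$ and $\alpha<\beta<\beta+w<1-\alpha$. Then $X_j^\beta(x)=\ran E_\beta$ is a closed linear subspace, and $\iota_w$ maps it densely into $X_j^{\beta+w}(x)$. The space $X_2^\beta(x)$ is invariant under $Q(x)$. If $y\in X_1^1(x)\cup X_2^1(x)$, then $X_j^\beta(x)$ is invariant under the Peirce projections of $y$.
\end{corollary}
\pf\ Only the invariance needs proof. On $V_2(x)$ the map $Q(x)$ commutes with $P^*$ and with the Mazur maps. The maps $G_t(y)$ also commute with $P^*$ and with the Mazur maps, so they preserve $X^\beta$. The left and right supports of $y$ commute with those of $x$, so $G_t(y)$ commutes with $P_j(x)$. Thus the linear space $X_j^\beta(x)$ is invariant under every $G_t(y)$, and hence under each $P_i(y)$.\qed

\subsection{The Peirce $2$-space}
In this subsection $x=h\ge0$, and $a\circ b=(ab+ba)/2$.

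\begin{lemma}\label{lem:jordan}
There is a normal positive unital projection $E_0$ on $eMe$ with $E\iota_{1/2}=\iota_{1/2}E_0$. Let $N$ be its range, and for $0\le\re z\le1$ let $N^z$ be the closure of $\iota_zN$. Then:
\begin{description}
\item[(a)] $N^z$ is the annihilator of $\iota_{1-\bar z}\ker E_0$ in $V_2^z$, and $N^\beta=X_2^\beta(x)$ for $0<\beta\le1$;
\item[(b)] $N^z\circ N^w\subset N^{z+w}$ whenever $\re(z+w)\le1$.
\end{description}
\end{lemma}
\pf\ The space $\ran E=X_2^{1/2}(x)$ is self-adjoint and contains $h^{1/2}$. Let $\xi\ne0$ be a self-adjoint element of it, with support $s$, and put $y=\xi^{[1]}$. By Corollary~\ref{cor:peirce}, $sh^{1/2}s=P_2(y)h^{1/2}$ belongs to $X_2^{1/2}(y)$. This element is positive with support $s$. Lemma~\ref{lem:interp}(b), applied at the point $y$, gives
\[
|\xi|=\iota^y_{1/2}(s)\in X_2^{1/2}(y)\subset X_2^{1/2}(x).
\]
Now let $\eta\ge0$ and $\xi=E\eta$. Then $\xi_-\in\ran E$, so
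\[
0\le\ip\eta{\xi_-}=\ip\xi{\xi_-}=-\|\xi_-\|^2 .
\]
Thus $E$ is positive.

The map $\iota_{1/2}$ is an order isomorphism of $[0,e]$ onto $[0,h^{1/2}]$. So $E\iota_{1/2}=\iota_{1/2}E_0$ defines a positive unital, hence contractive, projection $E_0$. Since $\ip{E_0a}{\iota_1b}=\ip a{\iota_1E_0b}$, it is normal, and its preadjoint $E_1$ satisfies $E_1\iota_1=\iota_1E_0$. Lemma~\ref{lem:interp} with $\kappa=0$ gives $N^\beta=\ran E_\beta=(\ran E)^{[\beta]}$ for $0<\beta\le1$. Together with $E_\beta^*=E_{1-\beta}$ and the isometries $\iota_{is}$, this proves (a).

Since $E$ commutes with even functions of $T$, the space $N\cap\cA$ is strong$^*$-dense in $N$ and invariant under $\cosh(wT/2)$. By \eqref{eq:mod}, $\Lambda_wN^\beta\subset N^{\beta+w}$ for $\beta,w>0$ with $\beta+w\le1$. By (a), this says that
\[
\Lambda_w^yX_2^\beta(y)\subset X_2^{\beta+w}(y)
\]
at $y=x$, and therefore at every point $y\in\Sigma$.

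Let $a\in N$ be positive and invertible in $eMe$, and take $y=(\iota_wa)^{[1]}$. Then $y\in\Sigma$ is positive with support $e$, so it has the same Peirce spaces as $x$. Also $\Lambda_w^y\eta=2(\iota_wa)\circ\eta$. Such elements $a$ span $N$. Hence
\[
\ip{(\iota_zb)\circ(\iota_wa)}{\iota_{1-\bar z-\bar w}c}=0\qquad(a,b\in N,\ c\in\ker E_0)
\]
for real $z,w>0$ with $z+w<1$. Analytic continuation and (a) give (b).\qed

\medskip

Let $\cZ\subset e\cR e$ be the weak$^*$-closed span of the spaces $N^{is}$, $s\in\mathbb R$. Let $\cX_2$ be the closure of $\cZ$ in $L^0$.

\begin{lemma}\label{lem:core}
$\cX_2$ is a Jordan $*$-subalgebra of $L^0$ which contains every $N^z$, and $\cX_2\cap L_\beta=N^\beta$ for $0<\beta\le1$.
\end{lemma}
\pf\ By Lemma~\ref{lem:jordan}(b), $\cZ$ and $\cX_2$ are Jordan $*$-algebras. Since $\cZ$ contains every $h^{is}$, it contains the von Neumann algebra which they generate. So $\cX_2$ contains $h^{z/2}$, and hence $h^{z/2}Nh^{z/2}$ and $N^z$.

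Let $k=1_{(1,\infty)}(h)$ and $c\in\ker E_0$, and consider the normal functional $\omega(b)=\tau((bc^*+c^*b)k)$. For $m\in V_2^{is}$ we have $mh^{-is}\in M$, so (F4) gives
\[
\tau(mk)=\tr(mh^{1-is})\int_1^\infty t^{is-2}\,dt .
\]
Hence
\[
\omega(b)=(1-is)^{-1}\ip{\Lambda_{1-is}b}c\qquad(b\in V_2^{is}).
\]
By Lemma~\ref{lem:jordan}, this vanishes for $b\in N^{is}$. So $\omega$ vanishes on $\cZ$.

Let $a\in\cX_2\cap L_\beta$. For bounded $f$ as in (F1), $u_af(|a|)$ is a limit in measure of a bounded sequence from $\cZ$, so it lies in $\cZ$. Taking strong limits, we get $a^{[is]}\in\cZ$. Thus $\ip{\Lambda_{1-z}a^{[z]}}c=0$ for imaginary $z$, and by analytic continuation also for $z=1$. So $a^{[1]}$ annihilates $\ker E_0$. By Lemma~\ref{lem:jordan}(a), $a\in N^\beta$.\qed

\section{Contractively complemented subspaces of $L^p(M)$}

\subsection{Assembling the Peirce spaces}

\begin{proposition}\label{prop:triple}
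In the setting of section 2, there is a closed subtriple $\cX$ of $L^0$ with $\cX\cap L_{1-\alpha}=\ran P^*$.
\end{proposition}
\pf\ A maximal family of mutually orthogonal non-zero elements of $\ran P^*$ is countable. Summing it with small positive weights and applying the Mazur map gives $x\in\Sigma$ with $X_0^\beta(x)=0$ for all $\beta$. We take $x=h\ge0$ and keep the notation of subsection 2.3.

Put $H=X_1^{1/2}(x)$, and let $\cX_1$ be the closed span in $L^0$ of the spaces $\iota_{is}H$, $s\in\mathbb R$. For $c\in eL^0e$ and $a,b\in P_1(x)L^0$, write
\[
\pi(c)a=ca+ac,\qquad (a|b)=2\{a,b,e\}=eab^*e+eb^*ae .
\]
Then $\pi(cdc)=\pi(c)\pi(d)\pi(c)$, and $\iota_z=\pi(h^z)$ on the Peirce $1$-space. We show that $\cX=\cX_2\oplus\cX_1$ has the required properties.

\smallskip
\emph{Step 1: $\pi(N)\iota_{is}H\subset\iota_{is}H$, and $\pi(\cX_2)\cX_1\subset\cX_1$.}
Let $c\in N$ be positive and invertible in $eMe$, let $\alpha<\beta<1-\alpha$, and let $w>0$ be small. The point $y=(\iota_{2w}c)^{[1]}\in\Sigma$ has the same Peirce spaces as $x$. On the Peirce $1$-space, $\iota_{2w}^y=\iota_w\pi(c)\iota_w$. By Corollary~\ref{cor:peirce} at $y$,
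\[
\iota_w\pi(c)\iota_wX_1^{\beta-w}(x)\subset X_1^{\beta+w}(x).
\]
The maps $\iota_w$ are injective, intertwine the projections $E_\beta$, and have dense range. So $\pi(c)$ preserves $X_1^\beta(x)$. By linearity this holds for all $c\in N$.

Fix $0<\delta<\frac12-\alpha$, and let $\xi\in\ran E_{1/2-\delta}$ and $\zeta\in\ker E_{1/2-\delta}$. Then
\[
\ip{\pi(c)\iota_{\delta+z}\xi}{\iota_{\delta-\bar z}\zeta}=0
\]
for real $|z|<\delta$, and hence for $z=is$. By density, $\pi(c)\iota_{is}H\subset\iota_{is}H$. So $\pi(\iota_{it}c)=\iota_{it/2}\pi(c)\iota_{it/2}$ preserves $\cX_1$. By (F2) so does $\pi(\cZ)$, and by continuity so does $\pi(\cX_2)$.

\smallskip
\emph{Step 2: $\{\cX_1,e,\cX_1\}=0$.}
Let $0\ne\xi\in H$, $y=\xi^{[1]}$, $v=u_\xi$ and $\alpha<\beta<1-\alpha$. By Corollary~\ref{cor:peirce}, $P_2(y)h^\beta\in X_2^\beta(y)$, and therefore $Q(y)h^\beta=vh^\beta v\in X^\beta$. This element lies in $V_0^\beta(x)$, so
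\begin{equation}\label{eq:zero}
vh^\beta v=0,\qquad P_2(y)h^\beta=0 .
\end{equation}
Apply analytic continuation to $vh^zvd^{1-z}$, where $d\in L_1$ is a faithful density. This gives $vh^{is}v=0$, and so $\xi h^{is}\xi=0$. By polarization, for $\xi,\xi'\in H$,
\[
2\{\iota_{is}\xi,e,\iota_{it}\xi'\}=\xi h^{i(s+t)}\xi'+\xi'h^{i(s+t)}\xi=0 .
\]

\smallskip
\emph{Step 3: $(\cX_1|\cX_1)\subset\cX_2$.}
Keep $\xi$ and $y$, and let $\alpha<z<z+w<1-\alpha$. By \eqref{eq:zero} and Corollary~\ref{cor:peirce},
\[
|y^*|^wh^z+h^z|y|^w=\iota^y_wP_1(y)h^z\in X^{z+w}.
\]
Since $|y|$ and $|y^*|$ commute with $e$, this element lies in $X_2^{z+w}(x)=N^{z+w}$. Pair it with $\iota_{1-\bar z-\bar w}\ker E_0$ and continue analytically to $w=1$, $z=ir$. This gives $\xi\xi^*h^{ir}+h^{ir}\xi^*\xi\in N^{1+ir}\subset\cX_2$. Polarizing, and taking $r=-s-t$, we obtain
\[
(\iota_{is}\xi|\iota_{it}\xi')=h^{is}\bigl(\xi\xi'^*h^{ir}+h^{ir}\xi'^*\xi\bigr)h^{is}\in\cX_2 .
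\]

\smallskip
\emph{Step 4: $\cX$ is a closed subtriple.}
It is closed because the Peirce projections are continuous on $L^0$. The Jordan $*$-algebra $\cX_2$ is a subtriple. For $a,b\in\cX_1$ and $c,d\in\cX_2$, multiplying block matrices gives
\begin{gather*}
\{c,a,d\}=0,\qquad 2\{c,d,a\}=\pi(c)\pi(d^*)a,\qquad 2\{a,b,c\}=(a|\pi(c^*)b),\\
\{a,c,b\}=\{\pi(c^*)a,e,b\}=0,\qquad aa^*a=\pi((a|a))a .
\end{gather*}
The last identity uses $aea=0$, from Step 2. By Steps 1 and 3, all these products lie in $\cX$.

\smallskip
\emph{Step 5: $\cX_1\cap L_{1/2}=H$.}
Suppose $\zeta\in\cX_1\cap L_{1/2}$ is orthogonal to $H$, and let $\xi\in H$. By Step 3 and Lemma~\ref{lem:core},
\[
m=h^{is/2}(\zeta|\iota_{is}\xi)h^{is/2}\in\cX_2\cap L_1=N^1 .
\]
For $c\in N$, Step 1 gives
\[
\ip mc=\ip\zeta{\pi(\iota_{-is}c)\iota_{is}\xi}=\ip\zeta{\iota_{-is/2}\pi(c)\iota_{is/2}\xi}=0 .
\]
So $m$ annihilates both $N$ and $\ker E_0$, and $m=0$. Hence $(\zeta|\cX_1)=0$. In particular $(\zeta|\zeta)=0$, and so $\zeta=0$.

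\smallskip
We now have $\cX_j\cap L_{1/2}=X_j^{1/2}(x)$ for $j=1,2$. Each $\cX_j$ is a closed subtriple, so the Mazur map gives $\cX_j\cap L_{1-\alpha}=X_j^{1-\alpha}(x)$. Finally, $P^*$ commutes with the Peirce projections and $X_0^{1-\alpha}(x)=0$. So $\ran P^*$ is the sum of these two spaces.\qed

\subsection{The structure theorem}
From now on $M$ is arbitrary.

\begin{theorem}\label{thm:1}
Let $1\le p<\infty$, $p\ne2$, and let $X$ be a closed subspace of $L^p(M)$. The following are equivalent.
\begin{description}
\item[(a)] $X$ is contractively complemented.
\item[(b)] $X=\cX\cap L^p(M)$ for some closed subtriple $\cX$ of $L^0$.
\item[(c)] For every $1\le q<\infty$, the Mazur image $X^{[1/q]}$ is a linear subspace of $L^q(M)$.
\item[(d)] There is a normal contractive projection of $M$ onto a $JW^*$-subtriple $Z$, with preadjoint $P_*$, such that
\[
X=\{x\in L^p(M):u_x|x|^p\in\ran P_*\}.
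\]
\end{description}
In this case every $X^{[1/q]}$ is contractively complemented, and one may take for $Z$ the support of $X$.
\end{theorem}
\pf\ (a)$\Rightarrow$(b). Suppose first that $M$ is $\sigma$-finite. By Lemma~\ref{lem:known}, $X$ is $\ran P^*$ (if $p<2$) or a Mazur image of it (if $p>2$), for some $P$ as in section 2. So Proposition~\ref{prop:triple} applies.

In general, let $\cX$ be the closed subtriple generated by $X$, and let $a\in\cX\cap L^p(M)$. Then $a$ lies in the closed subtriple generated by a countable subset of $X$. This subset is contained in $X_f=X\cap fL^p(M)f$ for some $\sigma$-finite projection $f$. If $X_f$ is contractively complemented, the first case applied to $fMf$ gives $a\in X_f$, as required.

For $p>1$, $X_f$ is contractively complemented by Lemma~\ref{lem:known}(a). For $p=1$, let $Z$ be the support of $X$, and let $0\ne b\in Z\cap fMf$. Choose $x\in X$ with $\ip xb\ne0$. Since $u_b\in Z$, formula \eqref{eq:CE} shows that $P_2(b)x\in X_f$. Also $\ip{P_2(b)x}b=\ip xb\ne0$. So Lemma~\ref{lem:known}(b) applies to $X_f$ and $Z\cap fMf$.

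(b)$\Rightarrow$(c). We have $X^{[1/q]}=\cX\cap L^q(M)$.

(b)$\Rightarrow$(a). For $p>1$ this follows from (c) and Lemma~\ref{lem:known}(a). Let $p=1$. Let $Z_0$ be the subtriple generated algebraically by the $u_x$, $x\in X$, and let $Z$ be its weak$^*$ closure. Each $u_x$, and hence each $a\in Z_0$, is the strong$^*$ limit of a bounded sequence from $\cX\cap\cR$. By (F2),
\[
a|x|+|x^*|a=2\{a,u_x,x\}\in\cX\cap L_1=X\qquad(a\in Z_0,\ x\in X).
\]
Since $X$ is weakly closed, the same holds for $a\in Z$. If $a\in Z$ annihilates $X$, then
\[
0=\ip{a|x|+|x^*|a}a=\|a|x|^{1/2}\|^2+\||x^*|^{1/2}a\|^2 .
\]
So $a$ is orthogonal to every $u_x$, hence to $Z$, and $a=0$. Now apply Lemma~\ref{lem:known}(b).

(c)$\Rightarrow$(b). The space $X^{[1/4]}$ is contractively complemented by Lemma~\ref{lem:known}(a). So it satisfies (b), and then so does $X$.

We have shown that (a) holds for $X$ if and only if it holds for $X^{[1]}$. By Lemma~\ref{lem:known}(c), the latter is equivalent to (d), with $Z$ the support.\qed

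\medskip

The next corollary shows that $X$ may be regarded as the $L^p$-space of its support. For $X=L^p(M)$ and $X'=L^p(M')$, it is a theorem of Sherman \cite{She}.

\begin{corollary}\label{cor:iso}
Let $1\le p<\infty$, $p\ne2$. Two contractively complemented subspaces $X\subset L^p(M)$ and $X'\subset L^p(M')$ are isometric if and only if their supports are isomorphic $JW^*$-triples. More precisely, if $\phi:X\to X'$ is a surjective linear isometry, then
\[
\phi_q:x^{[1/q]}\mapsto\phi(x)^{[1/q]}
\]
is a linear isometry for every $1\le q<\infty$.
\end{corollary}
\pf\ Let $P$ and $P'$ be contractive projections onto $X$ and $X'$. The graph of $\phi$ is contractively complemented in $L^p(M\oplus M')$, by the projection
\[
(a,a')\mapsto(b,\phi b),\qquad b=\tfrac12(Pa+\phi^{-1}P'a').
\]
By Theorem~\ref{thm:1} its Mazur image, which is the graph of $\phi_q$, is linear.

Thus $X$ and $X'$ are isometric if and only if $X^{[1]}$ and $X'^{[1]}$ are. These spaces are the preduals of the supports. Finally, the surjective isometries between $JW^*$-triples are the triple isomorphisms, and they are weak$^*$-continuous \cite{Chu}.\qed

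\begin{corollary}\label{cor:cc}
Let $1<p<\infty$, $p\ne2$. Every $2$-contractive projection $P$ on $L^p(M)$ is completely contractive. Its range is completely isometric to a corner $fL^p(M')f'$, for some von Neumann algebra $M'$ and projections $f,f'\in M'$.
\end{corollary}
\pf\ Let $X=\ran P$. The closed subtriple generated by $M_2(X)$ is invariant under left and right multiplication by scalar matrices. So it has the form $M_2(\cX)$, and $\cX\cap L^p(M)=X$ by Theorem~\ref{thm:1}. Since
\[
2\{e_{12}\otimes a,\,e_{22}\otimes b,\,e_{21}\otimes c\}=e_{11}\otimes ab^*c,
\]
we have $\cX\cX^*\cX\subset\cX$. Hence every $M_n(\cX)$ is a closed subtriple. So $M_n(X)$ is contractively complemented, with Mazur images $M_n(X^{[\beta]})$. By Lemma~\ref{lem:known}(a), the projection onto it is $\mathrm{id}\otimes P$.

Let $Z$ be the support of $X$. The support of $M_n(X)$ contains $M_n(Z)$, and both are duals of $M_n(X^{[1]})$, so they are equal. Thus $ZZ^*Z\subset Z$, and $Z$ is ternary isomorphic to a corner $fM'f'$ of its linking algebra. The induced map $\phi:X^{[1]}\to fL^1(M')f'$ is a complete isometry. By Corollary~\ref{cor:iso}, $(\mathrm{id}\otimes\phi)_p$ is a linear isometry. It agrees with $\mathrm{id}\otimes\phi_p$ on the elements $e_{ij}\otimes x$, so $\phi_p$ is a complete isometry.\qed

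\section{Contractively complemented Hilbertian spaces}

\subsection{Coordinates}
Let $(f_i)_{i\in I}$ be the standard basis of $\ell^2(I)$. We write $R$, $C$ and $\Phi$ for the row space, the column space, and the space of creation operators on the antisymmetric Fock space over $\ell^2(I)$. For $f\in\CC^n$ and $1\le k\le n$, let $c_k(f):\wedge^{k-1}\CC^n\to\wedge^k\CC^n$ be the creation operator. The operators $c_k(f)$ form the space $H_n^k$. We have $H_n^1=C_n$, $H_n^n=R_n$ and $\bigcap_kH_n^k=\Phi_n$ \cite{NR03,NR05}.

We use the following form of \cite[Theorem 3(b)]{NR03}; see also \cite[Theorem 3.15]{BW}. The operators $\bigoplus_kc_k(f)$ generate $\bigoplus_kB(\wedge^{k-1}\CC^n,\wedge^k\CC^n)$ as a ternary algebra. If $c:\CC^n\to M$ is linear and
\begin{equation}\label{eq:rank1}
c(f)c(f)^*c(f)=\|f\|^2c(f),
\end{equation}
then $\bigoplus_kc_k(f)\mapsto c(f)$ extends to a ternary homomorphism.

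Call $(c,W)$ a \emph{dual pair} if $c:\ell^2(I)\to M$ and $W:\ell^2(I)\to L^1(M)$ are linear isometries, $c$ satisfies \eqref{eq:rank1}, and $\ip{W(f)}{c(f)}=\|f\|^2$. The range of $W$ is then contractively complemented, by the projection $a\mapsto\sum_i\ip a{c(f_i)}W(f_i)$. Put
\[
W^p(f)=\|f\|\,W(f/\|f\|)^{[1/p]} .
\]

\begin{lemma}\label{lem:coord}
Let $(c,W)$ be a dual pair and $1\le p<\infty$. Then $W^p$ is a linear isometry. There are numbers $\lambda_{n,k}\ge0$, independent of $p$, such that for every $F\subset I$ with $|F|=n$ and all scalar matrices $b_i$,
\begin{equation}\label{eq:norm}
\Bigl\|\sum_{i\in F}b_i\otimes W^p(f_i)\Bigr\|_p^p=\sum_{k=1}^n\lambda_{n,k}\Bigl\|\sum_{i\in F}b_i\otimes c_k(f_i)\Bigr\|_p^p .
\end{equation}
The span of the $u_{W(f_i)}$, $i\in F$, is canonically completely isometric to the intersection of those $H_n^k$ for which $\lambda_{n,k}>0$. If $I$ is infinite, there is a unique probability measure $\mu$ on $[0,1]$ with
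\begin{equation}\label{eq:mu}
\lambda_{n,k}=\int_0^1t^{k-1}(1-t)^{n-k}\,d\mu(t).
\end{equation}
\end{lemma}
\pf\ For a unit vector $f$, the partial isometry $c(f)$ norms $W(f)$, so it extends $u_{W(f)}$. Hence $c(f)^*W(f)=|W(f)|$ and $W(f)c(f)^*=|W(f)^*|$ are self-adjoint. By polarization,
\[
c(f)^*W(g)=W(f)^*c(g),\qquad W(f)c(g)^*=c(f)W(g)^* .
\]
Consider a word whose letters are alternately of the forms $c(f)^*$ and $c(g)$. If one letter $c$ is replaced by $W$, these identities show that the result does not depend on the letter chosen.

Let $\cB$ be the finite dimensional $C^*$-algebra generated by the $c(f)^*c(g)$ with $f,g\in\CC^F$. It is a quotient of $\bigoplus_kB(\wedge^{k-1}\CC^F)$. Write its unit as a combination of words and make the replacement in each word, obtaining $D\in L^1(M)$. Moving the replaced letter shows that $D$ commutes with $\cB$, and that $W(f)=c(f)D$ for $f\in\CC^F$.

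The projections $q_i=c(f_i)^*c(f_i)$, $i\in F$, commute, and their supremum is the unit of $\cB$. Since $q_iD=|W(f_i)|$, we get $D\ge0$. It follows that
\[
W^p(f)=c(f)D^{1/p},\qquad u_{W(f)}=c(f)u_D\qquad(f\in\CC^F,\ \|f\|=1).
\]
So $W^p$ is linear on finitely supported vectors, and by continuity everywhere.

The functional $\tr(D\,\cdot)$ is a positive trace on $\cB$. It pulls back to $\sum_k\lambda_k\Tr_{\wedge^{k-1}\CC^F}$ for some $\lambda_k\ge0$, and this gives \eqref{eq:norm}. Multiplication by $u_D$ kills exactly the blocks with $\lambda_k=0$, which gives the statement about the $u_{W(f_i)}$.

Evaluating the trace at a minimal projection, we find
\begin{equation}\label{eq:lambda}
\lambda_k=\tr\Bigl(|W(f_j)|\prod_{i\in S}(1-q_i)\prod_{i\in F\setminus S}q_i\Bigr)
\end{equation}
for any $S\subset F$ with $|S|=k-1$ and any $j\in F\setminus S$. When one index is added to $F$, the right side splits into two terms of the same kind. Any two finite sets lie in a common one, so $\lambda_k=\lambda_{n,k}$ depends only on $n$ and $k$. Moreover
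\[
\lambda_{1,1}=1,\qquad\lambda_{n,k}=\lambda_{n+1,k}+\lambda_{n+1,k+1}.
\]
Hausdorff's moment theorem now gives \eqref{eq:mu}.\qed

\medskip

The next construction averages functionals used by Haagerup and Musat \cite{HM}.

\begin{lemma}\label{lem:exist}
For infinite $I$, every probability measure $\mu$ on $[0,1]$ arises from a dual pair.
\end{lemma}
\pf\ Let $M$ be the bidual of the CAR algebra over $\ell^2(I)$, and let $c(f)$ be the creation operators. Let $\omega_t$ be the gauge invariant quasi-free state with $\omega_t(c(f)c(f)^*)=t\|f\|^2$. Let $d$ be the density of $\omega=\int\omega_t\,d\mu(t)$, and put
\[
W(f)=c(f)d+dc(f).
\]
The anticommutation relations give $\ip{W(f)}{c(f)}=\|f\|^2$. For a unit vector $f$, the projection $q=c(f)^*c(f)$ commutes with $d$, and $c(f)=c(f)q=(1-q)c(f)$. So $\|W(f)\|\le\omega(q)+\omega(1-q)=1$, and $(c,W)$ is a dual pair.

Let $v$ be a product of projections $q_i$ or $1-q_i$ with $i\ne j$. Then $v$ commutes with $c(f_j)$, and
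\[
\tr(|W(f_j)|v)=\omega(q_jv)+\omega((1-q_j)v)=\omega(v).
\]
Under $\omega_t$ the projections $1-q_i$ are independent with mean $t$. So \eqref{eq:lambda} gives \eqref{eq:mu}.\qed

\subsection{The classification}
For infinite $I$, let $\Phi^p(\mu)$ be the range of $W^p$ for a dual pair with measure $\mu$. By \eqref{eq:norm}, its operator space structure depends only on $p$, $\mu$ and $|I|$.

\begin{theorem}\label{thm:2}
Let $1\le p<\infty$, $p\ne2$, and fix an infinite dimension $|I|$.
\begin{description}
\item[(a)] The contractively complemented Hilbertian subspaces of noncommutative $L^p$-spaces are exactly the spaces $\Phi^p(\mu)$, where $\mu$ is a probability measure on $[0,1]$.
\item[(b)] If $p$ is not an even integer, then $\Phi^p(\mu)$ and $\Phi^p(\nu)$ are completely isometric if and only if $\mu=\nu$. If $p=2m$, they are completely isometric if and only if $\mu$ and $\nu$ have the same moments of order less than $m$.
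\item[(c)] The support of $\Phi^p(\mu)$ is completely isometric to $C$ if $\mu=\delta_0$, to $R$ if $\mu=\delta_1$, to $R\cap C$ if $\mu$ is a proper convex combination of $\delta_0$ and $\delta_1$, and to $\Phi$ otherwise.
\end{description}
\end{theorem}
\pf\ (a) Each $\Phi^p(\mu)$ is Hilbertian by Lemma~\ref{lem:coord} and contractively complemented by Theorem~\ref{thm:1}. Conversely, let $X$ be Hilbertian and contractively complemented. It is isometric to the first column of a Schatten $p$-class, whose support is $C$. By Corollary~\ref{cor:iso}, there is a triple isomorphism $c$ of $\ell^2(I)$ onto the support of $X$. Let $W(f)$ be the element of the predual $X^{[1]}$ with $\ip{W(f)}{c(g)}=(f|g)_{\ell^2}$ for all $g$. Then $(c,W)$ is a dual pair, and $X$ is the range of $W^p$.

(b) The right side of \eqref{eq:norm} is unchanged by a unitary change of basis in $\CC^F$. By density, the norm on the left is the same for every orthonormal $n$-tuple in place of $(f_i)_{i\in F}$. So it is an invariant of complete isometry.

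Take $b_i=e_{1i}$, and put $g(s)=s^{p/2-1}$. Since $\sum_ic_k(f_i)c_k(f_i)^*=k$ on $\wedge^k\CC^n$, the invariant equals
\[
\sum_{k=1}^n\binom nk\lambda_{n,k}\,k^{p/2}
=n\sum_{j=0}^{n-1}\binom{n-1}j(\Delta^jg)(1)\int_0^1t^j\,d\mu(t),
\]
where $\Delta$ is the forward difference operator. By the mean value theorem, $(\Delta^jg)(1)$ is a value of $g^{(j)}$. It therefore vanishes only if $p=2m$ and $j\ge m$. So the invariants determine the stated moments. If $p$ is not an even integer, these are all the moments, and they determine $\mu$.

Conversely, let $p=2m$. The left side of \eqref{eq:norm} expands in terms of the numbers
\[
\tr\bigl(W^p(f_{i_1})^*W^p(f_{j_1})\cdots W^p(f_{i_m})^*W^p(f_{j_m})\bigr).
\]
By the proof of Lemma~\ref{lem:coord}, such a number equals
\[
\sum_k\lambda_{n,k}\Tr\bigl(c_k(f_{i_1})^*c_k(f_{j_1})\cdots c_k(f_{i_m})^*c_k(f_{j_m})\bigr),
\]
for any $F$ containing the indices. It vanishes unless $(j_1,\dots,j_m)$ is a rearrangement of $(i_1,\dots,i_m)$. In that case we may take $n=m$, and the $\lambda_{m,k}$ involve only moments of order less than $m$.

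(c) If $\mu$ gives mass to $(0,1)$, then every $\lambda_{n,k}$ is positive. Otherwise, for $n\ge2$, the only possibly non-zero ones are $\lambda_{n,1}=\mu(\{0\})$ and $\lambda_{n,n}=\mu(\{1\})$. Now apply Lemma~\ref{lem:coord}.\qed

\medskip

The proof of (a) also applies in finite dimensions. There \eqref{eq:norm} shows that the subspace is completely isometric to one of the Hilbertian subspaces of the Schatten classes found in \cite{AF78,AF92}.

We end by returning to $C^*$-algebras. Part (a) of the next theorem is \cite[Theorem 2(b)]{NR} without separability. Part (b) describes the ranges themselves, rather than their supports.

\begin{theorem}\label{thm:3}
Let $Y$ be a Hilbertian operator space of any infinite dimension.
\begin{description}
\item[(a)] If $Y$ is the range of a contractive projection on a $C^*$-algebra, or of a normal one on a von Neumann algebra, then its support in the sense of \cite{NR} is completely isometric to $R$, $C$, $R\cap C$ or $\Phi$.
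\item[(b)] $Y$ is contractively complemented in some $C^*$-algebra if and only if there is a completely contractive isometry of $Y$ onto $R$ or $C$. In that case $Y$ is contractively complemented in every operator space which contains it.
\end{description}
\end{theorem}
\pf\ The range of the adjoint projection (the preadjoint, in the normal case) is a contractively complemented Hilbertian subspace of an $L^1$-space. Its support is the support of $Y$. So (a) follows from Theorem~\ref{thm:2} with $p=1$.

Suppose $Y$ is contractively complemented in a $C^*$-algebra. A compression in the bidual maps $Y$ isometrically onto its support \cite[Example 1]{NR}, and compressions are completely contractive. Both $R\cap C$ and $\Phi$ compress isometrically onto $C$. This gives the required map.

Conversely, let $\phi$ be a completely contractive isometry of $Y$ onto $R$ or $C$. These two spaces are injective, so $\phi$ extends to a contraction $\tilde\phi$ on any operator space containing $Y$. Then $\phi^{-1}\tilde\phi$ is a contractive projection onto $Y$.\qed

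\end{document}
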